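\documentclass[leqno,11pt]{amsbook}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{Th}{Theorem}
\newtheorem*{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{Defn}{Definition}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ov}{\overline}
\newcommand{\tN}{\widetilde{N}}
\def\<{\langle}
\def\>{\rangle}

\title{Commuting root components and the $2$-local structure of groups of finite Morley rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\chapter*{Abstract}

The Cherlin--Zilber conjecture predicts that infinite simple groups of finite Morley rank are algebraic. In this paper their Sylow $2$-subgroups are shown to be algebraic, and their $2$-fusion is described. Let $G$ be a connected group of finite Morley rank without infinite elementary abelian $2$-subgroups. We prove that $G$ shares its Sylow $2$-subgroup with a connected complex reductive group $H$, that the Weyl group of $H$ has odd index in that of $G$, and that the $2$-fusion of $G$ is generated by that of $H$ and by the normalizer of a maximal $2$-torus. Nothing is assumed about the proper sections of $G$. The main tool is a $2$-local substitute for the centralizer of a root subgroup, analogous to Henke's commuting partial normal subgroups of localities.

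\chapter*{Introduction}

\section{Groups of finite Morley rank and the prime $2$}

The definable sets in a group of finite Morley rank carry a dimension which behaves like the dimension of a variety. Cherlin and Zilber conjectured that an infinite simple group of this kind is an algebraic group over an algebraically closed field. The conjecture has been studied mainly through Sylow $2$-subgroups, that is, maximal $2$-subgroups. It holds for groups containing an infinite elementary abelian $2$-subgroup \cite{ABC}, and a connected group with finite Sylow $2$-subgroups has no involutions \cite{BBC}. For the remaining groups there is a basic local problem: \emph{which Sylow $2$-subgroups occur, and how are their subgroups fused?} We fix some terminology to state the answer.

\begin{Defn}
Let $G$ be a group of finite Morley rank.
\begin{itemize}
\item We say that $G$ is of \emph{odd type} if it has no infinite elementary abelian $2$-subgroup. Finite Sylow $2$-subgroups are allowed.
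\item A \emph{$2$-torus} is a group isomorphic to $(\Z/2^\infty)^n$, and $n$ is its \emph{rank}. If $T$ is a maximal $2$-torus of $G$, then $W(G):=N_G(T)/C_G(T)$ is the \emph{Weyl group} of $G$.
\item For a Sylow $2$-subgroup $S$ of $G$, the \emph{fusion system} $\F_S(G)$ consists of the maps between finite subgroups of $S$ induced by conjugation in $G$.
\end{itemize}
\end{Defn}

\begin{Th}\label{T:main}
Let $G$ be a connected group of finite Morley rank of odd type, $S$ a Sylow $2$-subgroup of $G$, and $T$ the maximal $2$-torus of $S$. Then there is a connected reductive algebraic group $H$ over $\C$ and an identification of $S$ with a Sylow $2$-subgroup of $H$ such that the following hold.
\begin{itemize}
\item[(a)] $W(H)$ is a subgroup of odd index in $W(G)$.
\item[(b)] $\F_S(H)\subseteq\F_S(G)$, and $\F_S(G)$ is generated by $\F_S(H)$ and the maps induced by $N_G(T)$.
\item[(c)] If $W(H)=W(G)$, then $\F_S(H)=\F_S(G)$.
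\end{itemize}
\end{Th}

Conversely, every connected complex reductive group is of odd type, so this determines exactly which Sylow $2$-subgroups occur. Together with \cite{ABC}, it gives the following.

\begin{Cor}
A Sylow $2$-subgroup of an infinite simple group of finite Morley rank is isomorphic to a Sylow $2$-subgroup of a connected reductive group over an algebraically closed field.
\end{Cor}

\section{Reflections}

Keep the notation of Theorem~\ref{T:main} and put $W:=W(G)$. This finite group acts faithfully on the $\Z_2$-lattice $Y:=\operatorname{Hom}(\Z/2^\infty,T)$ and on $V:=Y\otimes\Q_2$. A \emph{reflection} is an involution of $W$ fixing a hyperplane of $V$.

\begin{Th}\label{T:Weyl}
The subgroup $W_0$ generated by the reflections has odd index in $W$.
\end{Th}

By the classification of $2$-adic reflection groups, $W_0$ is the direct product of a crystallographic Weyl group and $k\geq 0$ copies of the group $G_{24}\cong C_2\times GL_3(2)$. We obtain $W(H)$ from $W_0$ by replacing each $G_{24}$ with its subgroup $W(B_3)$ of index $7$. In particular, $\F_S(G)=\F_S(H)$ whenever $W$ is generated by $2$-elements and $k=0$.

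\section{Commuting root components}

In an algebraic group a reflection comes from a subgroup $SL_2$ or $PGL_2$, and these subgroups commute when the roots are strongly orthogonal. In $G$ no such subgroups are known to exist, and their natural substitutes are not known to commute.

A similar difficulty occurs for finite localities, where centralizers are badly behaved. Building on work of Chermak, Henke \cite{He} replaces the centralizer of a partial normal subgroup $\N$ by the largest partial normal subgroup $\N^\perp$ commuting with it in a weak sense. In a regular locality, $\N^\perp$ meets the Sylow subgroup in the elements which centralize all of $\N$, and not merely its Sylow subgroup; moreover, distinct components commute \cite[Theorems 1 and 4]{He}. The subgroups $K_s^\perp$ defined below play a similar role in $G$, and we borrow Henke's notation and phrasing for them. Write $W_2$ for the image of $S$ in $W$.

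\begin{Defn}\label{D:root}
Let $s\in W_2$ be a reflection. Put $D_s:=[T,s]$, let $T_s^+$ be the maximal $2$-torus of $C_T(s)$, and put $L_s:=C_G(T_s^+)$.
\begin{itemize}
\item The \emph{root coset} $\N_s$ is the set of elements of $S$ which induce $s$ on $T$ and are conjugate in $L_s$ to an element of $D_s$.
\item The \emph{root component} of $s$ is $K_s:=\<\N_s\>$.
\item For $y\in\N_s$ set $K_s^\perp:=C_S(K_s)\cap C_G^\circ(y)$.
\end{itemize}
\end{Defn}

\begin{Th}\label{T:perp}
Let $s\in W_2$ be a reflection and $y\in\N_s$.
\begin{itemize}
\item[(a)] $K_s$ is isomorphic to a Sylow $2$-subgroup of $SL_2(\C)$ or $PGL_2(\C)$. The index of $K_s^\perp$ in $C_S(K_s)$ is $1$ in the first case and $2$ in the second.
\item[(b)] $K_s^\perp$ is the largest subgroup $P$ of $C_S(K_s)$ such that $y$ is conjugate into $D_s$ under $C_G(P)$.
\item[(c)] Let $s'\in W_2$ be another reflection commuting with $s$. If no third reflection fixes $V^{\<s,s'\>}$ pointwise, then $K_{s'}\leq K_s^\perp$.
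\item[(d)] $K_s^\perp$ is the same whether it is formed in $G$ or in $H$.
\end{itemize}
\end{Th}

Part (c) supplies the one relation in $S$ which does not follow formally from the action on $T$. Part (d) supplies the information needed to pass from $S$ to its fusion system.

\section{Overview and comparison with earlier work}

The case where $T$ has rank one was treated by Deloro and Jaligot \cite{DJ1}. In higher rank, Berkman and Borovik \cite{BB} show that the Weyl group is a crystallographic reflection group, and identify $G$, under hypotheses which provide algebraic root subgroups. Such hypotheses are obtained by signalizer functor methods in a minimal counterexample to the conjecture \cite{Bu}. We know of no earlier description of $S$, $W$ or $\F_S(G)$ in arbitrary rank without assumptions on the sections of $G$.

Several ingredients come from homotopy theory. Recovering the normalizer of a torus from its rank one pieces goes back to Tits \cite{Ti} and, for $2$-compact groups, to Dwyer and Wilkerson \cite{DW}. The plan of treating first the normalizer and then centralizers of involutions follows Andersen and Grodal \cite{AG}. Lemma~\ref{L:model} is an analogue of the model theorem for constrained fusion systems \cite{BCGLO}. Fusion systems over groups like $S$ were introduced in \cite{BLO}.

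Theorem~\ref{T:Weyl} is proved in Chapter~\ref{S:refl}, and Theorem~\ref{T:perp} in Chapters~\ref{S:perp} and \ref{S:Sylow}. The Sylow subgroup is identified in Chapter~\ref{S:Sylow} and the fusion system in Chapter~\ref{S:fusion}.

\section{Background references}

Our general reference is \cite{BN}. The deeper facts we use about groups of finite Morley rank are collected in Theorem~\ref{T:facts}, and those about reflection groups in Theorem~\ref{T:reflfacts}. The theorems of \cite{He} concern finite objects, so we prove the analogues we need directly. The classification in \cite{ABC} is used only for the Corollary.

\numberwithin{section}{chapter}

\chapter{Some lemmas on $2$-tori and reflection groups}

Maps are written on the right. We write $d(X)$ for the smallest definable subgroup containing $X$, and $C_A^\circ(X)$ for the connected component of $C_A(X)$. Every $2$-torus of $A$ lies in $A^\circ$. A subgroup is called \emph{toral} if it lies in a $2$-torus.

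\begin{theorem}\label{T:facts}
Let $A$ be a group of finite Morley rank of odd type.
\begin{itemize}
\item[(a)] The Sylow $2$-subgroups of $A$ are conjugate, and each has a normal $2$-torus of finite index \cite{BP}.
\item[(b)] If $B\unlhd A$ is definable, the Sylow $2$-subgroups of $A/B$ are the images of those of $A$ \cite{PW}. In particular, definable sections of $A$ are of odd type.
\item[(c)] $N_A(U)/C_A(U)$ is finite for every $2$-torus $U$ \cite[Theorem 6.16]{BN}.
\item[(d)] If $A$ is connected, every $2$-element of $A$ is toral \cite[Theorem 3]{BC}.
\item[(e)] If $A$ is connected, so is $C_A(U)$ for every $2$-torus $U$ \cite[Theorem 1]{AB}.
\end{itemize}
\end{theorem}

\textbf{For the rest of the paper let $G$ be connected of odd type, let $S,T,W,W_0,W_2,Y,V$ be as in the introduction, and put $N:=N_G(T)$.} Theorem~\ref{T:facts} and the next lemma will often be used without reference.

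\begin{lemma}\label{L:basic}
\begin{itemize}
\item[(a)] $T$ is the set of $2$-elements of $C_G(T)$. So $S/T\cong W_2$ is a Sylow $2$-subgroup of $W$, and central $2$-elements of $G$ lie in $T$.
\item[(b)] Let $A\geq T$ be definable, $X\leq T$ and $g\in A$ with $X^g\leq T$. Then $g$ acts on $X$ as an element of $N_A(T)$.
\item[(c)] A $2$-subgroup normalizing a definable subgroup $J$ normalizes a maximal $2$-torus of $J$.
\item[(d)] For commuting $2$-elements $u,e$ of $G$, we have $e\in C_G^\circ(u)$ if and only if $\<u,e\>$ is toral, and so if and only if $u\in C_G^\circ(e)$.
\end{itemize}
\end{lemma}

\begin{proof}
A $2$-element of the connected group $C_G(T)$ lies in a $2$-torus commuting with $T$, hence in $T$. This gives (a). For (b), note that $T$ and $T^{g^{-1}}$ are conjugate in $C_A(X)$. A Sylow $2$-subgroup of $N_G(J)$ meets $J$ in a Sylow $2$-subgroup of $J$, which gives (c). As $u$ is toral, it is a central element of $C_G^\circ(u)$ and lies in all its maximal $2$-tori. This gives (d).
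\end{proof}

For $X\leq T$, the group $C_G^\circ(X)$ contains the connected group $C_G(T)$. We write $W(X)\leq W$ for its Weyl group. Thus an element of $N$ lies in $C^\circ_G(X)$ if and only if its image lies in $W(X)$.

\begin{lemma}\label{L:quotient}
Put $Z:=T\cap Z(G)$ and $\ov G:=G/d(Z)$. Then $\ov T\cong T/Z$ is a maximal $2$-torus of $\ov G$, with Weyl group $W$ and the same reflections. If $e\in T$ and $\ov e$ is an involution, then the preimage of $C_{\ov G}(\ov e)$ has connected component $C_G^\circ(e)$, which is a proper subgroup of $G$. In particular, $Z(\ov G)$ has no involutions.
\end{lemma}

\begin{proof}
The group $Td(Z)$ is abelian with $2$-torsion $T$, so $N_{\ov G}(\ov T)=\ov N$. As $W$ is finite and centralizes $Z$, passing from $T$ to $\ov T$ removes a trivial direct summand from $V$. This proves the first claim. On the preimage of $C_{\ov G}(\ov e)$, the map $g\mapsto[e,g]$ is a homomorphism into the finite group $\Omega_1(Z)$ with kernel $C_G(e)$. Since $e\notin Z$, the rest follows.
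\end{proof}

A \emph{$\Z_2$-root datum} is a finite reflection group on a $\Z_2$-lattice $Y$, together with an invariant family of submodules $\Z_2b_s$ of rank one, one for each reflection $s$, such that $[Y,s]\leq\Z_2b_s\leq Y\cap[Y\otimes\Q_2,s]$.

\begin{theorem}\label{T:reflfacts}
\begin{itemize}
\item[(a)] An irreducible finite reflection group over $\Q_2$ is a crystallographic Weyl group or $G_{24}$ \cite{ClE}.
\item[(b)] Every $\Z_2$-root datum is the product of the $2$-adic completion of the root datum of a connected complex reductive group and copies of one root datum of rank $3$ with group $G_{24}$ \cite{DW,AG}.
\item[(c)] In the latter datum, the reflections are all conjugate and act non-trivially on $Y/2Y$. The group $G_{24}$ induces $GL_3(2)$ on $Y/2Y$, and the stabilizer of a non-zero vector is a reflection subgroup $W(B_3)$ \cite{DW}.
\item[(d)] Every involution in a finite reflection group over $\Q_2$ is a product of pairwise commuting reflections.
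\end{itemize}
\end{theorem}

For Weyl groups, (d) is \cite[Lemma 5]{Ca}. The general case follows since $W(B_3)$ has odd index in $G_{24}$. Recall also that a finite subgroup of $GL(Y)$ embeds in $GL(Y/4Y)$. So if it acts trivially on $Y/2Y\cong\Omega_1(T)$, it is elementary abelian.

\chapter{Reflections}\label{S:refl}

\section{Root cosets}

Let $s\in W_2$ be a reflection, and use Definition~\ref{D:root}. The $2$-torus $D_s$ has rank one; let $z_s$ be its involution. Then $T=D_sT_s^+$ and $C_T(s)=\<z_s\>T_s^+$. The group $L_s$ is connected. Its Weyl group fixes a hyperplane and so equals $\<s\>$.

\begin{lemma}\label{L:coset}
The set $\N_s$ is a coset $yD_s$, and its elements are conjugate under $D_s$. They have order $2$ or $4$, and are conjugate in $L_s$ to an element $x_s\in D_s$. If the order is $4$, then $y^2=z_s$. If the order is $2$, then $T=D_s\times T_s^+$.
\end{lemma}

\begin{proof}
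An element of $S$ inducing $s$ lies in $L_s$, so it is conjugate in $L_s$ to some $dt$ with $d\in D_s$ and $t\in T_s^+\leq Z(L_s)$. Multiplying it by $t^{-1}$ gives an element $y\in\N_s$ conjugate to $d$. The coset $yD_s$ is the $D_s$-class of $y$, so it lies in $\N_s$. If $yt'\in\N_s$ with $t'\in T_s^+$, then $dt'$ is conjugate into $D_s$ under $L_s$, hence under $\<s\>$. So $t'\in D_s$, and $\N_s=yD_s$.

The element $y^2\in T$ is conjugate to $d^2$ in $L_s$, so it lies in $D_s$. It is fixed by $s$, so $y^2\in\<z_s\>$. If $y^2=1$, then $y$ is conjugate to $z_s$ in $L_s$. Hence $z_s$ is not central in $L_s$, and $z_s\notin T_s^+$.
\end{proof}

Call $s$ \emph{dihedral} or \emph{quaternion} according as $y$ has order $2$ or $4$, and set
\[\ker(s):=T_s^+\ \text{ if $s$ is dihedral},\qquad \ker(s):=C_T(s)\ \text{ if $s$ is quaternion}.\]
In both cases $x_s\notin\ker(s)$. If $n\in N$ and $K_s^n\leq S$, then $n$ maps $\N_s$ to $\N_{s^n}$. So the type and the kernel are defined by conjugation for all reflections in $W$. Dihedral reflections centralize $\Omega_1(T)$, so any two of them commute.

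Let $a_s$ generate $Y\cap[V,s]$. Put $b_s:=2a_s$ if $s$ is dihedral, and $b_s:=a_s$ otherwise. This defines a $\Z_2$-root datum with group $W_0$. If $G$ is complex reductive, it is the usual one, and $\ker(s)$ is the kernel of the root on $T$.

\begin{lemma}\label{L:kernel}
Let $X\leq T$. A reflection $s$ lies in $W(X)$ if and only if $X\leq\ker(s)$. If so, and if $s\in W_2$, then the elements of $\N_s$ are conjugate to $x_s$ in $C_G^\circ(XT_s^+)$.
\end{lemma}

\begin{proof}
We may assume $s\in W_2$; let $y\in\N_s$. If $X\leq T_s^+$, then $y\in L_s\leq C_G^\circ(X)$. If $s$ is quaternion, an element of $L_s$ conjugating $y$ to $x_s$ centralizes $y^2=x_s^2=z_s$. So $y$ lies in a $2$-torus centralizing $C_T(s)$. Hence $X\leq\ker(s)$ implies $s\in W(X)$.

Suppose $s\in W(X)$, so that $X\leq C_T(s)$. The centralizer of $T_s^+$ in $C_G^\circ(X)$ is connected and contains $y$. In this group $y$ is conjugate into $T$, necessarily to $x_s^{\pm1}$. This proves the last claim. If $s$ is dihedral, it also shows that $z_s=x_s$ is not central in this group. So $z_s\notin XT_s^+$, which means $X\leq T_s^+$.
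\end{proof}

\section{The proof of Theorem~\ref{T:Weyl}}

\begin{proof}[Proof of Theorem~\ref{T:Weyl}]
We show by induction on the Morley rank that every $2$-element of $W$ lies in $W_0$. By Lemma~\ref{L:quotient} we may assume that $Z(G)$ has no involutions. Then by induction,
\begin{equation}\label{E:ind}
\text{for each involution $e\in T$, every $2$-element of $W(\<e\>)$ lies in $W_0$.}
\end{equation}
A $2$-element of $W$ with a non-zero fixed vector centralizes a $2$-torus $U\neq1$. As $C_G(U)$ is connected, it lies in $W_0$ by \eqref{E:ind}.

\smallskip
\emph{Case 1: $W_0=1$.} Suppose $|W|$ is even. Then the only involution of $W$ is $-1$, and $T$ has rank at least $2$. Let $u\in S$ invert $T$. It centralizes $E:=\Omega_1(T)$. Choose $g$ with $u^g\in T$. By Lemma~\ref{L:basic}(c), applied to $C_G(u^g)$, we may assume that $E^g$ normalizes $T$. Now $E^g$ induces a group of order at most $2$ on $T$, so $e^g\in T$ for some involution $e\in E$. Thus $\<u,e\>$ is toral and $-1\in W(\<e\>)$, contradicting \eqref{E:ind}.

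\smallskip
\emph{Case 2: $W_0\neq1$.} Let $w\in W$ be a $2$-element. It suffices to find $w'\in W_0w$ with a non-zero fixed vector, for then the $2$-part of $w'$ lies both in $W_0$ and in $W_0w$.

Let $W_1$ be an irreducible factor of $W_0$, acting on the summand $V_1$ of $V$. Let $m$ be the length of the $\<w\>$-orbit of $V_1$, and let $v$ be the restriction of $w^m$ to $V_1$. We claim that $v$ preserves each class of reflections of $W_1$. If there is more than one class, then $W_1$ is a Weyl group with two root lengths, whose squares have ratio $2$ or $3$. As $v$ has finite order, it multiplies the invariant form by $\pm1$. None of $\pm2,\pm3$ is a square in $\Q_2$, so $v$ cannot interchange the two classes.

Hence, for some $r\in W_1$, the element $rv$ normalizes the line $\Q_2a_s$ of a reflection $s\in W_1$, and acts on it as $\pm1$. Replacing $r$ by $sr$ if necessary, $rv$ fixes $a_s$. Put $w':=rw$. Then $(w')^m$ acts on $V_1$ as $rv$, so $w'$ fixes $\sum_{i=0}^{m-1}a_s(w')^i\neq0$.
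\end{proof}

Applying the theorem to $C_G^\circ(X)$ gives:
\begin{equation}\label{E:noroots}
\text{if $W(X)$ contains no reflection, then $T$ is a Sylow $2$-subgroup of $C_G^\circ(X)$.}
\end{equation}

\chapter{Commuting root components}\label{S:perp}

\textbf{Throughout this chapter let $s\in W_2$ be a reflection and $y\in\N_s$. We drop the index $s$ from $D_s$, $T_s^+$, $K_s$, $x_s$ and $z_s$.}

As $D$ is transitive on $\N_s$ and centralizes $C_S(K)$, the subgroup $K^\perp$ does not depend on $y$. It contains $T^+$. Moreover,
\begin{equation}\label{E:xnot}
x\notin C_G^\circ(y).
\end{equation}
Indeed, otherwise $y\in C_G^\circ(x)$ by Lemma~\ref{L:basic}(d), and then $x\in\ker(s)$ by Lemma~\ref{L:kernel}.

\begin{lemma}\label{L:perp}
If $s$ is quaternion, then $K^\perp=C_S(K)$. If $s$ is dihedral, then $C_S(K)=K^\perp\times\<z\>$. For every $X\leq\ker(s)$, some element of $C_G^\circ(XT^+)$ centralizes $K^\perp\cap N_S(X)$ and conjugates $y$ to $x^{\pm1}$.
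\end{lemma}

\begin{proof}
Put $L:=C_G^\circ(XT^+)$ and $P:=C_S(K)\cap N_S(X)$. The $2$-group $P\<x\>$ normalizes $L$ and $\<y\>$, so it normalizes a maximal $2$-torus $T'$ of $C_L^\circ(y)$. By Lemma~\ref{L:kernel} and the conjugacy of maximal $2$-tori in $C_L^\circ(y)$, we have $T'=T^h$ and $y\in D^h$ for some $h\in L$. As $D^h=[T',N_L(T')]$, the group $P\<x\>$ normalizes $D^h$ and acts on it by signs.

The group $C_G(D^h)$ is connected, so it lies in $C_G^\circ(y)$. If $y$ has order $4$, then $P$ centralizes $D^h$, since it centralizes $y$. If $y$ has order $2$, then $z=x\in P$ inverts $D^h$ by \eqref{E:xnot}, so $P=C_P(D^h)\times\<z\>$. In both cases $P_0:=P\cap K^\perp$ equals $C_P(D^h)$. Taking $X=1$ gives the first two statements.

The group $J:=C_L^\circ(P_0)$ contains $D$ and $D^h$. So $y$ is conjugate in $J$ into a maximal $2$-torus of $J$ containing $D$. This torus centralizes $DT^+=T$ and hence lies in $T$. The resulting conjugate of $y$ is therefore $x^{\pm1}$.
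\end{proof}

\begin{lemma}\label{L:commute}
Let $X\leq T$, and let $s\neq s'$ be commuting reflections in $W_2\cap W(X)$. Let $U$ be the maximal $2$-torus of $C_T(\<s,s'\>)$. If $s$ and $s'$ are the only reflections in $W(X)$ centralizing $U$, then $K_{s'}\leq K^\perp$.
\end{lemma}

\begin{proof}
Replacing $X$ by $XU$, we may assume that $s$ and $s'$ are the only reflections of $M:=C_G^\circ(X)$. Let $y'\in\N_{s'}$ and $x':=x_{s'}$. We have $D_{s'}\leq T^+\leq K^\perp$, so it is enough to show $y'\in K^\perp$.

The element $y'$ centralizes $D$. Each of $y,y'$ normalizes the root coset of the other, so $[y,y']\in D\cap D_{s'}\leq D\cap T^+$. If $s$ is quaternion, then $[y,y']\in\<z\>$ and $[y,x]=z$, so $y'$ or $y'x$ centralizes $K$. If $s$ is dihedral, then $y'$ centralizes $K$. By Lemma~\ref{L:perp}, in either case $y'$ or $b:=y'x$ lies in $K^\perp$.

Suppose $b\in K^\perp$. By Lemma~\ref{L:perp}, $y$ is conjugate into $D$ under $C_M(b)$. So $C_M^\circ(b)$ contains the non-abelian $2$-group $K=\<D,y\>$. On the other hand $x\in T_{s'}^+$, so $b$ is conjugate to $x'x$ in $M$ by Lemma~\ref{L:kernel}. The element $x'x$ lies in neither $\ker(s)$ nor $\ker(s')$. By Lemma~\ref{L:kernel} and \eqref{E:noroots}, the Sylow $2$-subgroups of $C_M^\circ(x'x)$ are abelian. This is a contradiction.
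\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:perp}(a)--(c)]
Part (a) follows from Lemmas~\ref{L:coset} and \ref{L:perp}, and (c) is Lemma~\ref{L:commute} with $X=1$. By Lemma~\ref{L:perp}, $K^\perp$ has the property in (b). If $P$ has this property, then $P$ centralizes a $2$-torus containing $y$. The centralizer of that torus is connected, so $P\leq C_G^\circ(y)$.
\end{proof}

\chapter{The Sylow $2$-subgroup}\label{S:Sylow}

\section{A model for the normalizer of $T$}

We have no control over $C_G(T)$ beyond its $2$-elements, so we first replace $N$ by an extension of $W$ by $T$.

\begin{lemma}\label{L:model}
There is an extension $\tN$ of $W$ by $T$, containing $S$ as the preimage of $W_2$, with the following property. For each $w\in W$, the elements of $\tN$ over $w$ and the elements of $N$ over $w$ induce the same maps between subgroups of $S$.
\end{lemma}

\begin{proof}
For $R\leq W_2$ let $S_R$ be its preimage in $S$. This is a Sylow $2$-subgroup of the preimage of $R$ in $N$. So if $R^w\leq W_2$, some element of $N$ over $w$ induces an isomorphism $f_w\colon S_R\to S_{R^w}$.

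This map is unique up to conjugation by $T$. Indeed, let $c\in C_G(T)$ normalize $S_R$. It acts on $S_R$ through the $2$-group $Z^1(R;T)$. Hence its image in $d(c)/C_{d(c)}(S_R)$ is a $2$-element, and lifts to a $2$-element of $d(c)$. That element lies in $T$ and acts on $S_R$ as $c$ does.

The maps $f_w$ show that the class of $S$ in $H^2(W_2;T)$ is stable. As $T$ is a $2$-group, the class extends to $W$ \cite[XII.10.1]{CE}. This gives an extension $\tN\geq S$, and maps $\tilde f_w\colon S_R\to S_{R^w}$ induced by $\tN$.

The maps $f_w$ and $\tilde f_w$ agree on $T$ and modulo $T$, so they differ by a class $c(R,w)\in H^1(R;T)$. Both families respect composition up to conjugation by $T$, and they agree for $w\in W_2$. So $c$ is a $1$-cocycle on the orbit category of $2$-subgroups of $W$, with values in the functor $H^1(-;T)$. The higher limits of this functor vanish, since it is a Mackey functor with values in $2$-groups \cite[Proposition 5.14]{JM}. Thus $c$ is the coboundary of a family $b(R)\in H^1(R;T)$. As $c$ vanishes on inclusions, $b(R)$ is the restriction of $b(W_2)$. Twisting the embedding $S\to\tN$ by an automorphism of $S$ representing $b(W_2)$ makes $c$ trivial. Finally, a map $P\to S$ induced by $N$ or $\tN$ extends to $PT$, which is some $S_R$.
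\end{proof}

By Lemma~\ref{L:model}, the root cosets in $S$ extend uniquely to a $\tN$-invariant family of cosets $\N_s=y_sD_s\subseteq\tN$, indexed by all reflections $s\in W$.

\section{The group $H$}

Decompose the root datum of $G$ as in Theorem~\ref{T:reflfacts}(b), and let $T_1,\dots,T_k$ be the direct factors of $T$ belonging to the copies of $G_{24}$. By Theorem~\ref{T:Weyl}, $W_2\leq W_0$. So $S$ centralizes an involution in each $T_i$. Let $Z_0$ be generated by one such involution for each $i$, and put $W_H:=C_{W_0}(Z_0)$.

By Theorem~\ref{T:reflfacts}(c), $W_H$ has odd index in $W$, contains $W_2$, and is generated by the reflections $s$ with $Z_0\leq\ker(s)$. It has no factor $G_{24}$. So these reflections and their $b_s$ form the root datum of a connected complex reductive group $H$. We identify $T$ with the $2$-torsion of a maximal torus of $H$. Then $W(H)=W_H$ and $Z_0\leq Z(H)$.

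\begin{prop}\label{P:Sylow}
There is an identification of $S$ with a Sylow $2$-subgroup of $H$, extending the identity on $T$, such that:
\begin{itemize}
\item[(a)] $G$ and $H$ have the same root cosets in $S$, and the same kernels $\ker(s)$ for the reflections $s\in W_H$;
\item[(b)] $N_H(T)$ induces the same maps between subgroups of $S$ as the preimage of $W_H$ in $N$.
\end{itemize}
\end{prop}

\begin{proof}
Let $s_1,\dots,s_l$ be simple reflections of $W_H$, and let $n_i\in H$ be their standard representatives. By Tits \cite{Ti}, the group $\tN_H:=\<T,n_1,\dots,n_l\>$ is an extension of $W_H$ by $T$. It is presented over $T$ by the relations $t^{n_i}=t^{s_i}$, $n_i^2=b_{s_i}(-1)$ and the braid relations. Here $b_{s_i}(-1)$ is $z_{s_i}$ or $1$ according as $s_i$ is quaternion or dihedral.

Choose $y_i\in\N_{s_i}\subseteq\tN$. These elements satisfy the first two kinds of relations by Lemma~\ref{L:coset}. Let $i\neq j$, and let $m$ be the order of $s_is_j$. If $m=2$, then $s_i$ and $s_j$ are the only reflections of $W_H$ fixing $V^{\<s_i,s_j\>}$. After conjugating them into $W_2$ under $W_H$, Lemma~\ref{L:commute} with $X=Z_0$ shows that $y_i$ and $y_j$ commute.

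Let $m\geq3$, and put $p:=y_iy_jy_i\cdots$ and $q:=y_jy_iy_j\cdots$, with $m$ factors each. Write $p=y_iu$ and $q=uy_h$ with $h\in\{i,j\}$. Then $y_i^u\in\N_{s_h}$, so $q^{-1}p=y_h^{-1}y_i^u\in D_{s_h}$. Interchanging $i$ and $j$ gives $q^{-1}p\in D_{s_i}\cap D_{s_j}$. Write
\[a_{s_i}s_j=a_{s_i}-ca_{s_j},\qquad a_{s_j}s_i=a_{s_j}-c'a_{s_i},\qquad c,c'\in\Z_2.\]
Then $cc'\in\{1,2,3\}$, so we may assume that $c$ is a unit. Thus $s_j$ moves $z_{s_i}$ and fixes $z_{s_j}$. Hence $D_{s_i}\cap D_{s_j}=1$ and $p=q$.

So $n_i\mapsto y_i$ defines an isomorphism from $\tN_H$ onto the preimage of $W_H$ in $\tN$. This preimage contains $S$, and $\tN_H$ contains a Sylow $2$-subgroup of $H$. Every root coset of $H$ is conjugate to some $n_iD_{s_i}$, which gives (a). By the uniqueness of the maps $f_w$ in the proof of Lemma~\ref{L:model}, applied to $H$, the groups $N_H(T)$ and $\tN_H$ induce the same maps between subgroups of $S$. This gives (b).
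\end{proof}

\textbf{From now on we fix this identification.}

\section{Comparing $K_s^\perp$ in $G$ and $H$}

\begin{lemma}\label{L:plane}
Let $s\neq s'$ be commuting reflections in $W_2$ with $s$ dihedral, let $y'\in\N_{s'}$, and let $U$ be the maximal $2$-torus of $C_T(\<s,s'\>)$. Then $y'$ centralizes $K_s$. It lies in $K_s^\perp$ if and only if $s$ and $s'$ are the only reflections of $W_H$ centralizing $U$.
\end{lemma}

\begin{proof}
The first claim was seen in the proof of Lemma~\ref{L:commute}, and that lemma, with $X=Z_0$, gives one implication. Suppose there are further reflections centralizing $U$. As $s$ commutes with its conjugates, they generate with $s,s'$ a group of type $B_2$, whose reflections we call $s,s',\sigma,\sigma'$. We may assume that this group lies in $W_2$. Now $s'$ is conjugate to $s$, so it is dihedral. The reflections $\sigma,\sigma'$ do not commute with $s$, so they are quaternion.

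The corresponding root subgroups of $H$ generate $SO_5(\C)$, with $\sigma,\sigma'$ belonging to the long roots. Put $z:=z_s$ and $z':=z_{s'}$, and choose $y\in\N_s$, $y_\sigma\in\N_\sigma$ and $y_{\sigma'}\in\N_{\sigma'}$. In $SO_5(\C)$ we see the following facts about $S$:
\begin{itemize}
\item $K_\sigma$ and $K_{\sigma'}$ commute, and $x_\sigma^{\pm1}x_{\sigma'}^{\pm1}\in\{z,z'\}$;
\item $yy'$ and $y_\sigma y_{\sigma'}$ are conjugate under $D_sD_{s'}$, since both invert the maximal torus of $SO_5(\C)$.
\end{itemize}
Write $\sim$ for conjugacy in $M:=C_G(U)$. As $\sigma$ is quaternion, $y_{\sigma'}\in K_\sigma^\perp$. So Lemmas~\ref{L:perp} and \ref{L:kernel} give
\[yy'\sim y_\sigma y_{\sigma'}\sim x_\sigma^{\pm1}y_{\sigma'}\sim x_\sigma^{\pm1}x_{\sigma'}\sim z.\]
If $y'\in K_s^\perp$, the same lemmas give $yy'\sim zy'\sim zz'$. But $z\not\sim zz'$, because $C_M^\circ(z)$ has the single reflection $s'$, while $C_M^\circ(zz')$ has the two reflections $\sigma,\sigma'$.
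\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:perp}(d)]
By Lemma~\ref{L:perp} we may assume that $s$ is dihedral. Each of $G$ and $H$ gives a homomorphism $C_S(K_s)\to\{\pm1\}$ whose kernel is its version of $K_s^\perp$. Let $\delta$ be the product of these two homomorphisms. They agree on $C_T(K_s)=T_s^+\times\<z_s\>$. An element of $C_S(D_s)$ normalizes $\N_s$, so it can be multiplied by an element of $D_s$ to centralize $K_s$. Hence $\delta$ is a character of $C_S(K_s)/C_T(K_s)\cong C_{W_2}(D_s)$.

By Proposition~\ref{P:Sylow}(b), conjugation over an element of $W_H$ can be carried out in both $G$ and $H$, so it respects $\delta$. We may therefore assume that $C_{W_2}(D_s)$ is a Sylow $2$-subgroup of $W^s:=C_{W_H}(D_s)$. For the same reason, $\delta$ takes equal values on $W^s$-conjugate elements. By the focal subgroup theorem it extends to a character of $W^s$.

As the stabilizer of a vector in a Weyl group, $W^s$ is generated by reflections. Each of these is conjugate in $W^s$ to a reflection $s'\in C_{W_2}(D_s)$. Lemma~\ref{L:plane}, applied to $G$ and to $H$, gives $\delta(s')=1$. So $\delta$ is trivial.
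\end{proof}

\chapter{The fusion system}\label{S:fusion}

\section{Frames}

\begin{definition}
A \emph{frame} of $G$ is a triple $(X,(y_s)_{s\in\Sigma},R)$ such that:
\begin{itemize}
\item $X\leq T$, and the set $\Sigma$ of reflections in $W(X)$ consists of pairwise commuting elements of $W_2$;
\item $y_s\in\N_s$ for each $s\in\Sigma$;
\item $R\leq N_S(X)$ contains all $x_s$ and $y_s$, and permutes the subgroups $\<y_s\>$.
\end{itemize}
An automorphism $\rho$ of $R$ is \emph{adapted} to the frame if it is induced by an element of $C_G^\circ(X)$ and satisfies $y_s\rho=y_s$ and $x_s\rho=x_sy_s^{\pm1}$ for all $s\in\Sigma$.
\end{definition}

As $W_2\leq W_H$, a frame of $G$ is also a frame of $H$, by Lemma~\ref{L:kernel} and Proposition~\ref{P:Sylow}(a). Conversely, a frame of $H$ becomes a frame of $G$ when $X$ is replaced by $XZ_0$. This replacement does not change $C_H^\circ(X)$.

\begin{lemma}\label{L:frame}
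Every frame of $G$ has an automorphism which is adapted to it both in $G$ and in $H$.
\end{lemma}

\begin{proof}
Put $M:=C_G^\circ(X)$. By Lemma~\ref{L:commute}, $K_{s'}\leq K_s^\perp$ for distinct $s,s'\in\Sigma$. By Lemma~\ref{L:perp}, some $g_s\in M$ conjugates $y_s$ into $D_s$ and centralizes all the other $K_{s'}$. The product of the $g_s$ conjugates each $y_s$ into $D_s$ simultaneously.

Let $F:=\<y_s:s\in\Sigma\>$. Then $R$ normalizes a maximal $2$-torus $T'$ of $C_M^\circ(F)$. By the previous paragraph, $T'=T^h$ for some $h\in M$ with $y_s\in D_s':=D_s^h$ for all $s$. The $D_s'$ are the commutators of $T'$ with the reflections of $N_M(T')$, and $y_s$ lies in only one of them. So $R$ permutes the $D_s'$ in the same way as the $\<y_s\>$.

An element $r\in N_R(\<y_s\>)$ centralizes or inverts $D_s'$. In the first case $r\in C_G^\circ(y_s)$. By \eqref{E:xnot}, $x_s$ inverts $D_s'$. So in the second case $rx_s\in C_G^\circ(y_s)$, and $r\notin C_G^\circ(y_s)$. If $r$ centralizes $y_s$, then $r$ or $ry_s$ centralizes $K_s$. Therefore
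\begin{equation}\label{E:sign}
r\in N_R(\<y_s\>)\text{ centralizes }D_s'\iff r\in\<y_s\>K_s^\perp .
\end{equation}

For each $R$-orbit on $\Sigma$, choose a representative $s$, an element $t_s\in D_s'$ with $t_s^2=y_s$, and a right transversal to $N_R(\<y_s\>)$ in $R$ containing $1$. For $r$ in this transversal put $t_{s^r}:=t_s^r$. After replacing some $y_s$ by their inverses, $t_s^2=y_s$ for all $s\in\Sigma$. For all $r\in R$ and $s\in\Sigma$ we now have
\[t_s^r=t_{s^r}^{\varepsilon(r,s)}\quad\text{with }\varepsilon(r,s)=\pm1.\]
By \eqref{E:sign}, these signs depend only on the transversals and the subgroups $K_s^\perp$. With $t':=\prod_{s\in\Sigma}t_s\in M$ we get
\[r^{t'}=r\prod_{s\,:\,\varepsilon(r,s)=-1}y_{s^r}\qquad(r\in R).\]
So $t'$ induces an automorphism $\rho$ of $R$. It fixes each $y_s$. The element $x_s$ inverts $D'_s$, and it centralizes $D'_{s'}$ for $s'\neq s$ by \eqref{E:sign}. Hence $x_s\rho=x_sy_s$, and $\rho$ is adapted in $G$.

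Carry out the same construction in $H$, with the same representatives and transversals. By Theorem~\ref{T:perp}(d) it gives the same signs, and so the same automorphism.
\end{proof}

\section{Generation}

\begin{prop}\label{P:gen}
Let $\G\subseteq\F_S(G)$ be closed under composition, restriction and inverses. Suppose that $\G$ contains the maps induced by $N$ and, for each frame, the restrictions to finite subgroups of some adapted automorphism. Then $\G=\F_S(G)$.
\end{prop}

\begin{proof}
Consider the definable subgroups $A\leq G$ such that $A^\circ=C_G^\circ(X)$ for some $X\leq T$, and $S_A:=S\cap A$ is a Sylow $2$-subgroup of $A$. We show by induction on the Morley rank that $\F_{S_A}(A)\subseteq\G$. The case $A=G$ is the assertion.

Put $Z:=T\cap Z(A^\circ)$. Then $Z\unlhd A$ and $A^\circ=C_G^\circ(Z)$. If $Z=T$, then $A\leq N$, so we may assume $Z\neq T$. Set $\ov A:=A/d(Z)$. Let $P\leq S_A$ be finite, and let $g\in A$ with $P^g\leq S_A$. Write $c_g$ for conjugation by $g$.

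\smallskip
\emph{Step 1: If $\ov P$ centralizes an involution $\ov e\in\ov T$ with $\ov e^{\,g}\in\ov T$, then $c_g|_P\in\G$.}

Choose a conjugate $\ov f\in\ov T$ of $\ov e$ such that $S\cap B$ is a Sylow $2$-subgroup of the preimage $B$ of $C_{\ov A}(\ov f)$. By Sylow's theorem in $B$, there are $n,n'\in A$ with $\ov e^{\,n}=\ov f=\ov e^{\,gn'}$ which conjugate $PT$ and $P^gT$, respectively, into $S\cap B$. They normalize $T$, and $n^{-1}gn'\in B$. By Lemma~\ref{L:quotient}, applied to $A^\circ$, we have $B^\circ=C_G^\circ(Z\<f\>)<A^\circ$, where $f\in T$ lifts $\ov f$. The claim follows by induction.

\smallskip
\emph{Step 2: Let $u\in S_A\cap A^\circ$ with $\ov u$ an involution, and let $R$ be the preimage in $S_A$ of $C_{\ov{S_A}}(\ov u)$. Then there is $a\in A$ with $R^a\leq S_A$ and $\ov u^{\,a}\in\ov T$, such that $c_a$ lies in $\G$ on every finite subgroup of $R$.}

Put $\ov E:=\Omega_1(\ov T)\cap C_{\ov A}^\circ(\ov u)$. Suppose first that $\ov E\neq1$. Then $\ov R$ centralizes an involution $\ov e\in\ov E$, and $\<\ov u,\ov e\>$ is toral. Choose a Sylow $2$-subgroup of the preimage of $C_{\ov A}(\<\ov u,\ov e\>)$ containing $R$, and let $a$ conjugate it into $S_A$. The image of its maximal $2$-torus contains $\<\ov u,\ov e\>$. So $\<\ov u,\ov e\>^a\leq\ov T$, and Step 1 applies to $c_a$.

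Suppose now that $\ov E=1$. Then $\ov u$ centralizes no non-trivial $2$-torus of $\ov T$, so it inverts $\ov T$. We work in $\ov{A^\circ}$. By Theorem~\ref{T:Weyl}, $-1$ lies in its reflection group. Let $s$ be one of its reflections. Theorem~\ref{T:reflfacts}(d), applied to $-s$, shows that $-1$ is a product of pairwise commuting reflections, one of which is $s$.

If $s$ were quaternion in $\ov{A^\circ}$, the involution $\ov e$ of $\ov{D_s}$ would lie in the kernels of all these reflections. Then $\ov u\in C^\circ_{\ov A}(\ov e)$ by Lemma~\ref{L:kernel}, so $\ov e\in\ov E$ by Lemma~\ref{L:basic}(d). This is a contradiction. Hence all reflections of $\ov{A^\circ}$ are dihedral.

The set $\Sigma$ of reflections in $W(Z)$ therefore generates an elementary abelian normal subgroup of $N_A(T)/C_A(T)$. So $\Sigma\subseteq W_2$, and $\ov T$ is the direct product of the $\ov{D_s}$. By Lemma~\ref{L:commute} the $K_s$ commute, so the product of the $\ov{K_s}$ is direct as well. We may choose $y_s\in\N_s$ with $\ov u=\prod_{s\in\Sigma}\ov{y_s}$. As $R$ permutes the $K_s$ and fixes $\ov u$, it permutes the involutions $\ov{y_s}$.

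We have $K_s\cap d(Z)=\<y_s^2\>$, since $\ov{y_s}$ is an involution and $Z\leq\ker(s)$. So $R$ permutes the subgroups $\<y_s\>$, and $\ov{x_s}$ is the involution of $\ov{D_s}$. Thus $R$ contains all $x_s$ and $y_s$, and $(Z,(y_s),R)$ is a frame.

Let $\rho$ be the adapted automorphism given by the hypothesis. It is induced by an element of $A^\circ$. Let $t$ be the product of square roots of the $x_s$, taken in the $D_s$. Then $[R,t]\leq\<x_s:s\in\Sigma\>$, so $t\in T$ normalizes $R$. Moreover $y_s^t=y_sx_s$ and $(y_sx_s)\rho\in\<x_s\>$. So $c_t$ followed by $\rho$ is the required map.

\smallskip
\emph{Step 3: If there is $u\in S_A\cap A^\circ$ such that $\ov u$ is an involution centralizing $\ov P$ and $u^g\in S_A$, then $c_g|_P\in\G$.}

Let $a$ and $a'$ be given by Step 2 for $u$ and $u^g$. Then Step 1 applies to $P^a$ and $a^{-1}ga'$.

\smallskip
\emph{Step 4: The general case.}

Choose $v\in T$ such that $\ov v$ is an involution in $Z(\ov{S_A})$, and put $v':=v^{g^{-1}}$. Both elements lie in the preimage $C$ of $C_{\ov{A^\circ}}(\ov P)$. Sending $c\in C$ to the class of $p\mapsto[p,c]$ is a homomorphism $C\to H^1(P;d(Z))$ with kernel $C_0:=C_{A^\circ}(P)d(Z)$. So $C/C_0$ is a definable abelian section of exponent dividing $|P|$, and hence a finite $2$-group. It follows that the Sylow $2$-subgroups of $C$ are conjugate under $C_0$, and so under $C_{A^\circ}(P)$.

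Multiplying $g$ on the left by an element of $C_{A^\circ}(P)$ does not change $c_g|_P$. We may thus assume that $\<v,v'\>$ is a $2$-group. Then $\<v,v'\>Z$ is the set of $2$-elements of $\<v,v'\>d(Z)$, so it is normalized by $P$. Hence $\<P,v,v'\>^h\leq S_A$ for some $h\in A$. Now Step 3 applies to $c_h$ on $P$, with $u=v$. It also applies to $c_{h^{-1}g}$ on $P^h$, with $u=(v')^h$. So $c_g|_P\in\G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
The identification and part (a) are given by Proposition~\ref{P:Sylow} and the construction of $H$.

Apply Proposition~\ref{P:gen} to $H$, with $\G:=\F_S(H)\cap\F_S(G)$. Its hypotheses hold by Proposition~\ref{P:Sylow}(b) and Lemma~\ref{L:frame}. Hence $\F_S(H)\subseteq\F_S(G)$. Now apply it to $G$, with $\G$ generated by $\F_S(H)$ and the maps induced by $N$. Its hypotheses hold by Lemma~\ref{L:frame}, and this proves (b). Part (c) follows from (b) and Proposition~\ref{P:Sylow}(b).
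\end{proof}

\begin{proof}[Proof of the Corollary]
An infinite simple group of finite Morley rank is connected. If it is of odd type, Theorem~\ref{T:main} applies. Otherwise it is a simple algebraic group over an algebraically closed field of characteristic $2$, by the main theorem of \cite{ABC}.
\end{proof}

\section{Final remarks}

Our results do not prove the Cherlin--Zilber conjecture in odd type. We do not show that $H$ is simple when $G$ is, nor that $W(H)=W(G)$. For example, the minimal configuration in \cite{DJ2} with $S=T$ of rank $2$ and three conjugate involutions corresponds to a torus $H$. Nor do we exclude factors $G_{24}$. This is the Weyl group of the exotic $2$-compact group $DI(4)$, which has a saturated fusion system \cite{BLO}, so one cannot expect to exclude it by arguments about $2$-fusion alone.

\end{document}
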